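# Monotonicity on every poset is testable with $n^{o(1)}$ adaptive queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2002, the best monotonicity tester for arbitrary $n$-element posets has used $O(\sqrt{n/\varepsilon})$ queries. Yoshida recently showed that this is essentially optimal for non-adaptive testers of real-valued functions. We show that for every poset and every fixed $\varepsilon$ there is an adaptive one-sided tester for real-valued functions that makes $n^{O(1/\log\log n)}$ queries. With $r\le\frac12\log\log n$ rounds of adaptivity, the worst-case complexity is $n^{\Theta(1/r)}$. We also show that polylogarithmically many queries do not suffice: on some posets, adaptive two-sided testers need $2^{(\log n)^{1/3-o(1)}}$ queries, even for Boolean functions.

## 1. Introduction

Let $(V,\preceq)$ be a known poset with $n$ elements. A function $f:V\to\mathbb R$ is *monotone* if $u\preceq v$ implies $f(u)\le f(v)$. It is *$\varepsilon$-far* if more than $\varepsilon n$ values must be changed to make it monotone.

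An *$\varepsilon$-tester* queries values of $f$. It accepts monotone functions and rejects $\varepsilon$-far functions, each with probability at least $2/3$. It is *one-sided* if it always accepts monotone functions. It uses *$r$ rounds* if its queries come in $r$ batches, each chosen after the previous batches are answered. Non-adaptive testers use one round. As usual in this model, only queries are counted. We write $\log$ for $\log_2$.

### Previous work

Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky [11] gave a non-adaptive tester with $O(\sqrt{n/\varepsilon})$ queries for every poset. They proved a non-adaptive lower bound of $n^{\Omega(1/\log\log n)}$ for Boolean functions. They also showed that the Boolean problem is equivalent to testing assignments of a 2-CNF, vertex covers, and cliques.

Yoshida [14] proved a non-adaptive lower bound of $\Omega_\eta(n^{1/2-\eta}/\sqrt\varepsilon)$ for real-valued functions, for every $\eta>0$. He also determined the non-adaptive exponent in terms of the sizes of the transitive reduction and closure.

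Better testers are known for special classes of posets [6, 11, 14]. To my knowledge, $O(\sqrt n)$ has remained the best general bound for constant $\varepsilon$, even for adaptive testers of Boolean functions. The best adaptive lower bound I know of for constant $\varepsilon$ is $\Omega(\log n)$, which already holds on a line [4, 8, 9, 10].

### Results

**Theorem 1.** For every $n$-element poset, every $\varepsilon\in(0,1)$ and every integer $r\ge1$, there is a one-sided $\varepsilon$-tester for monotonicity of real-valued functions that uses at most $r$ rounds and at most
$$\max\left\{n^{1/r},\ (2^{13}/\varepsilon)^{2^{r+3}}\right\}^{48}$$
queries.

For fixed $\varepsilon$, taking $r=\lfloor\frac12\log\log n\rfloor$ gives $n^{O(1/\log\log n)}$ queries. Letting $r$ grow slowly gives $n^{o(1)}$ queries whenever $\varepsilon=n^{-o(1)}$. Together with [14], this shows that adaptivity lowers the worst-case exponent from $1/2$ to $0$. In particular, the adaptive exponent is $0$ throughout the phase diagram of [14].

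The dependence on the number of rounds is optimal, up to the constant in the exponent.

**Theorem 2.** For every large $n$ there is an $n$-element poset on which, for every $r\ge1$, every $r$-round $\frac1{10}$-tester for real-valued functions needs $\Omega(n^{1/(6r)})$ queries, even with two-sided error.

Thus for fixed $\varepsilon\le1/10$ and $1\le r\le\frac12\log\log n$, the worst-case $r$-round complexity is $n^{\Theta(1/r)}$. With unlimited adaptivity, the complexity is still superpolylogarithmic.

**Theorem 3.** For every large $n$ there is an $n$-element poset of height two on which every $10^{-6}$-tester for Boolean functions needs
$$\exp\left(\Omega\left((\log n/\log\log n)^{1/3}\right)\right)$$
queries, even if it is adaptive and has two-sided error.

Theorem 1 also applies to other properties. A *majority operation* on $\Sigma$ is a map $\mathrm{maj}:\Sigma^3\to\Sigma$ that returns $a$ whenever at least two of its arguments equal $a$.

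**Corollary 4.** Fix $\varepsilon>0$ and a finite alphabet $\Sigma$. Every nonempty property $\Pi\subseteq\Sigma^n$ closed under a coordinatewise majority operation has a one-sided $\varepsilon$-tester with $n^{O(1/\log\log n)}$ queries.

This covers the satisfying assignments of any 2-CNF. It also covers the vertex covers, independent sets and cliques of any graph, and the Lipschitz functions from any finite metric space to a fixed finite set of integers.

### Ideas and credit

By the minimax theorem, it suffices to find a violation when $f$ is drawn from a known distribution, together with a large matching $M$ of violated pairs. We query random vertices, which makes the remaining values nearly pairwise independent on average, at a coarse resolution. We then consider the posterior edge probabilities $P(u,v)=\Pr[(u,v)\in M]$.

If $P$ puts substantial weight inside a small set, we recurse into that set. Otherwise $P$ has few large singular values. In that case, independence on average implies near-independence along the edges of $P$, and an edge drawn from $P$ is violated with noticeable probability.

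The conditioning step is the pinning lemma of Montanari [12] and Raghavendra and Tan [13]. The passage from global to local correlation follows Barak, Raghavendra and Steurer [3]. The link between small sets and the number of large eigenvalues is due to Arora, Barak and Steurer [1]. We prove the versions we need.

Theorem 2 uses Yoshida's quadratic construction [14] and Fischer's Ramsey argument [10]. Theorem 3 combines nearly orthogonal vectors and margins, as in [11], with a hidden family of rare halfspaces. Related hidden families appear in [5, 7].

## 2. The tester

### 2.1 Setup

Let $(V,E)$ be a loopless digraph with $N\ge1$ vertices. In Sections 2.1–2.5, $f$ is injective and is identified with the linear order it induces on $V$. After each round, an algorithm learns the relative order of all vertices it has queried. An arc $(u,v)\in E$ is *violated* if $f(u)>f(v)$. The algorithm *succeeds* if it queries both ends of a violated arc.

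A *prior* is a distribution on pairs $(f,M)$, where $M$ is a set of vertex-disjoint arcs violated by $f$. Its *density* is $\mathbb E|M|/N$.

We use an integer $B\ge 2$, an integer $r\ge0$ and a real $\delta$ satisfying
$$0<\delta\le2^{-13},\qquad N\le B^r,\qquad \delta^{2^{r+3}}\ge 1/B. \tag{A}$$
In particular $1/B\le\delta^8$.

**Proposition 5.** Assume (A). For every prior of density at least $\delta$, some algorithm succeeds with probability at least $1/(B\delta^2)$, using at most $\max(r,1)$ rounds of at most $B^{45}$ queries each.

The algorithm may depend on the prior. The proof uses three lemmas.

### 2.2 One round of sampling

Suppose $N>B^5$. Put $R=B^5$ and $T=B^{44}$. Choose *pivots* $p_1,\dots,p_R\in V$ independently and uniformly. Define the *bucket* of each vertex by
$$c(v)=|\{i:f(p_i)<f(v)\}|\in\{0,\dots,R\}.$$
Choose $t$ uniformly from $\{0,\dots,T-1\}$, and choose $w_1,\dots,w_t\in V$ independently and uniformly. Querying all these vertices in one round reveals
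$$\omega=\big(p_1,\dots,p_R;\ t;\ w_1,\dots,w_t;\ c(w_1),\dots,c(w_t)\big).$$

Write $I_\omega$ for mutual information, in nats, under the conditional law given $\omega$. Call $\omega$ *good* if:

- **(G1)** $\mathbb E[\,|M|\mid\omega]\ge\delta N/2$.
- **(G2)** $\sum_v\Pr[c(v)=a\mid\omega]\le N/B^2$ for every $a$.
- **(G3)** $N^{-2}\sum_{u,v}I_\omega(c(u);c(v))\le B^{-42}$.

**Lemma 6.** Under (A), if the prior has density at least $\delta$, then $\omega$ is good with probability at least $\delta/2$.

*Proof.* Since $|M|\le N/2$ and $\mathbb E|M|\ge\delta N$, condition (G1) holds with probability at least $\delta$.

Let $Z=\sum_a(|c^{-1}(a)|/N)^2$. For fixed $f$, two vertices whose ranks differ by $g$ share a bucket with probability $(1-g/N)^R$. Hence
$$\mathbb EZ\le\frac1N\Big(1+2\sum_{g=1}^{N-1}(1-g/N)^R\Big)\le\frac1N+\frac2{R+1}\le\frac3{B^5}.$$
If (G2) fails, then $\mathbb E[Z\mid\omega]>B^{-4}$ by Jensen's inequality. By Markov's inequality this has probability at most $3/B\le\delta/4$.

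For fixed pivots and fixed $v,w_1,\dots,w_T$, the chain rule gives
$$\sum_{t=0}^{T-1}I\big(c(v);c(w_{t+1})\mid c(w_1),\dots,c(w_t)\big)\le\ln(R+1)\le B.$$
Average this over the pivots and over uniform $v,w_1,\dots,w_T$. It follows that the left side of (G3) has expectation at most $B/T=B^{-43}$. So (G3) fails with probability at most $1/B\le\delta/4$. ∎

### 2.3 A spectral lemma

For a nonnegative $V\times V$ matrix $P$ and $U\subseteq V$, write $P(U)=\sum_{u,v\in U}P(u,v)$. Call $P$ *spread* if
$$P(U)\le\delta^{2^i}|U|\quad\text{for every integer }i\ge1\text{ and every }U\text{ with }|U|\le N/B^i.$$
Let $\|\cdot\|_{S_p}$ denote the Schatten $p$-norm, the $\ell_p$-norm of the singular values.

**Lemma 7.** Assume (A) with $r\ge1$. Let $P$ be spread, and suppose $W=P+P^{\mathsf T}$ has row sums at most $1$. Let $0\le P'\le P$ entrywise. If a real matrix $C$ satisfies $\|C\|_{S_1}\le N$ and $\|C\|_{S_2}\le B^{-21}N$, then
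$$\Big|\sum_{u,v}P'(u,v)C(u,v)\Big|\le\delta^4N.$$

*Proof.* **Step 1: small principal submatrices have small norm.** Let $i\ge1$, and let $g\ge0$ be supported on a set $U$ with $|U|\le N/B^i$. Then
$$\sum_{u,v}W(u,v)\min(g_u,g_v)^2=\int_0^\infty W(\{v:g_v^2>x\})\,dx\le2\delta^{2^i}\|g\|_2^2.$$
The bound on the row sums gives $\sum_{u,v}W(u,v)\max(g_u,g_v)^2\le2\|g\|_2^2$. By Cauchy–Schwarz, $g^{\mathsf T}Wg\le2\delta^{2^{i-1}}\|g\|_2^2$. The principal submatrix $W_U$ is symmetric and nonnegative, so
$$\|W_U\|_{\rm op}\le2\delta^{2^{i-1}}\le\delta^{2^{i-2}}. \tag{1}$$

**Step 2: a trace bound.** Put $\theta_i=2B^i/N$. Let $g\ge0$ with $\|g\|_1\le1$. The vector $Wg$ has the same two properties. Entrywise,
$$Wg-\theta_i\le W(g-\theta_i)_+.$$
The set on which $g$ or $Wg$ exceeds $\theta_i$ has size at most $2/\theta_i=N/B^i$. Applying (1) to this set gives
$$\|(Wg-\theta_i)_+\|_2\le\delta^{2^{i-2}}\|(g-\theta_i)_+\|_2. \tag{2}$$

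Define $\ell$ by $\delta^\ell=1/B$, so that $\ell\ge2^{r+3}$. Let $k_i=\lceil2^{2-i}\ell\rceil$. Every $h\ge0$ with $\|h\|_1\le1$ satisfies $\|\min(h,\theta_i)\|_2\le\sqrt{\theta_i}$. Applying (2) $k_i$ times therefore gives
$$\|W^{k_i}g\|_2\le\|g\|_2/B+\sqrt{\theta_i}.$$
Since $\theta_{i+1}=B\theta_i$ and $B\ge4$,
$$\|g\|_2\le2\sqrt{\theta_{i+1}}\quad\Longrightarrow\quad\|W^{k_i}g\|_2\le2\sqrt{\theta_i}.$$

Each standard basis vector $e_u$ has norm $1\le2\sqrt{\theta_{r+1}}$. Apply the implication successively for $i=r,r-1,\dots,1$. With $k=\sum_{i=1}^rk_i\le4\ell+r\le5\ell$, we obtain
$$\operatorname{tr}W^{2k}=\sum_u\|W^ke_u\|_2^2\le4N\theta_1=8B.$$

**Step 3: Hölder's inequality.** Both $P'$ and its transpose lie entrywise between $0$ and $W$. Hence
$$\|P'\|_{S_{2k}}^{2k}=\operatorname{tr}\big((P'P'^{\mathsf T})^k\big)\le\operatorname{tr}W^{2k}\le8B.$$
Let $s=2k/(2k-1)$. Interpolation between $\ell_1$ and $\ell_2$ gives
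$$\|C\|_{S_s}\le\|C\|_{S_1}^{1-1/k}\|C\|_{S_2}^{1/k}\le NB^{-21/k}.$$
By Hölder's inequality for Schatten norms, the sum in the lemma has absolute value at most
$$N(8B\cdot B^{-42})^{1/(2k)}\le NB^{-20/k}\le NB^{-4/\ell}=\delta^4N.\qquad∎$$

### 2.4 A spread posterior yields a violation

**Lemma 8.** Assume (A) and $N>B^5$. Let $\omega$ be good, and put $P(u,v)=\Pr[(u,v)\in M\mid\omega]$. If $P$ is spread, then some arc of $E$ is violated with conditional probability at least $\delta^4$.

*Proof.* All probabilities in this proof are conditional on $\omega$. Since $M$ is a matching, $P+P^{\mathsf T}$ has row sums at most $1$. Put $\gamma=\delta/32$ and define
$$\mathrm{hi}(v)=\max\{a:\Pr[c(v)\ge a]\ge\gamma\},\qquad \mathrm{lo}(v)=\min\{a:\Pr[c(v)\le a]\ge\gamma\}.$$
Let $P'(u,v)=P(u,v)$ if $\mathrm{hi}(u)>\mathrm{lo}(v)$, and $P'(u,v)=0$ otherwise. We first show that $P'$ has large total weight.

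For each bucket $a$, let
$$U_a=\{v:\ a\in\{\mathrm{lo}(v),\mathrm{hi}(v)\}\text{ and }\Pr[c(v)=a]\ge\gamma\}.$$
By (G2), $|U_a|\le N/(\gamma B^2)\le N/B$. Each vertex lies in at most two of these sets. Since $P$ is spread,
$$\sum_aP(U_a)\le2\delta^2N.$$

For a given outcome of $f$, call $v$ *atypical* if $c(v)>\mathrm{hi}(v)$, or $c(v)<\mathrm{lo}(v)$, or $c(v)\in\{\mathrm{lo}(v),\mathrm{hi}(v)\}$ but $v\notin U_{c(v)}$. Each vertex is atypical with probability at most $4\gamma$. So the expected number of arcs of $M$ with an atypical end is at most $4\gamma N$.

If $(u,v)\in M$ has no atypical end, then
$$\mathrm{hi}(u)\ge c(u)\ge c(v)\ge\mathrm{lo}(v).$$
Either $\mathrm{hi}(u)>\mathrm{lo}(v)$, or all four numbers equal some $a$ and $u,v\in U_a$. Taking expectations and using (G1),
$$P'(V)\ge\delta N/2-4\gamma N-2\delta^2N\ge\delta N/4. \tag{3}$$

Now let $X_u=\mathbf 1[c(u)\ge\mathrm{hi}(u)]$ and $Y_v=\mathbf 1[c(v)\le\mathrm{lo}(v)]$. Each has mean at least $\gamma$. Consider the covariance matrix
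$$C=\mathbb E\big[(X-\mathbb EX)(Y-\mathbb EY)^{\mathsf T}\big].$$
It is an average of outer products of vectors of length at most $\sqrt N$, so $\|C\|_{S_1}\le N$. Pinsker's inequality gives $C(u,v)^2\le\frac12I_\omega(c(u);c(v))$, so $\|C\|_{S_2}\le B^{-21}N$ by (G3).

By Lemma 7 and (3),
$$\sum_{u,v}P'(u,v)\,\mathbb E[X_uY_v]\ge\frac{\gamma^2\delta N}{4}-\delta^4N=(2^{-12}\delta^3-\delta^4)N\ge\delta^4N.$$
Since $P'(V)\le N$, some pair with $P'(u,v)>0$ has $\mathbb E[X_uY_v]\ge\delta^4$. This pair is an arc of $E$. Whenever $X_uY_v=1$, we have $c(u)\ge\mathrm{hi}(u)>\mathrm{lo}(v)\ge c(v)$, and hence $f(u)>f(v)$. ∎

### 2.5 Proof of Proposition 5

Fix $B$ and use strong induction on $r$.

If $N\le B^5$, query every vertex. This succeeds with probability at least $\Pr[M\ne\emptyset]\ge2\delta\ge1/(B\delta^2)$. This case includes all $r\le5$.

Otherwise, perform the sampling round of Section 2.2, which uses at most $R+T\le B^{45}$ queries. If $\omega$ is not good, stop. If it is good, compute $P(u,v)=\Pr[(u,v)\in M\mid\omega]$. There are two cases.

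*Case 1: $P$ is spread.* Query the arc given by Lemma 8. The conditional success probability is at least $\delta^4\ge1/(B\delta^4)$.

*Case 2: $P$ is not spread.* There are $i\ge1$ and a nonempty set $U$ with $|U|\le N/B^i$ and $P(U)>\delta^{2^i}|U|$. In particular $i\le r$.

Condition on $\omega$, restrict $f$ to $U$, and keep the arcs of $M$ inside $U$. This gives a prior on the induced digraph, with density at least $\delta'=\delta^{2^i}$. The parameters $|U|$, $r-i$ and $\delta'$ satisfy (A), because
$$|U|\le B^{r-i},\qquad (\delta')^{2^{r-i+3}}=\delta^{2^{r+3}}.$$
Run the algorithm given by induction. Its conditional success probability is at least $1/(B\delta'^2)\ge1/(B\delta^4)$.

In both cases we use at most $r$ rounds in total. By Lemma 6, the overall success probability is at least
$$\frac\delta2\cdot\frac1{B\delta^4}\ge\frac1{B\delta^2}.\qquad∎$$

### 2.6 Proofs of Theorem 1 and Corollary 4

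*Proof of Theorem 1.* Let $E=\{(u,v):u\prec v\}$. Break ties between values of $f$ using a fixed linear extension of the poset. This gives a linear order with exactly the same violated arcs as $f$.

Take a maximal set $M$ of vertex-disjoint violated arcs. On the set $V_0$ of unmatched vertices, $f$ is monotone. This restriction extends to a monotone function on $V$: assign to $v$ the value $\max\{f(u):u\in V_0,\ u\preceq v\}$, or $\min f$ if that set is empty. So if $f$ is $\varepsilon$-far, then $|M|>\varepsilon n/2$.

Put $\delta=2^{-13}\varepsilon$, $\Lambda=\max\{n^{1/r},\delta^{-2^{r+3}}\}$ and $B=\lceil\Lambda\rceil$. Then (A) holds with $N=n$.

Consider the following finite zero-sum game. One player picks a deterministic algorithm as in Section 2.1, with at most $r$ rounds of at most $B^{45}$ queries each. The other picks a linear order having at least $\delta n$ vertex-disjoint violated arcs. (If no such order exists, the tester can always accept.) The first player wins if the algorithm succeeds.

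Every mixed strategy of the second player gives a prior of density at least $\delta$. By Proposition 5 and averaging over the algorithm's coins, some deterministic algorithm wins against it with probability at least $1/B$. By the minimax theorem, a single randomized algorithm succeeds with probability at least $1/B$ on every such order.

Run $2B$ independent copies of this algorithm in parallel, and reject if a violated arc is found. Monotone functions are always accepted. Far functions are rejected with probability at least $1-e^{-2}>2/3$. The number of queries is at most
$$2rB^{46}\le B^{47}\le(2\Lambda)^{47}\le\Lambda^{48}.\qquad∎$$

*Proof of Corollary 4.* Given $x\in\Sigma^n$, call $S\subseteq[n]$ *consistent* if some member of $\Pi$ agrees with $x$ on $S$.

If all subsets of $S$ of size at most two are consistent, then so is $S$. This is the Baker–Pixley argument [2]. For $|S|\ge3$, induction gives three members of $\Pi$ that agree with $x$ on $S$ except possibly at one coordinate each, with the three coordinates distinct. Their majority agrees with $x$ on all of $S$.

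Now take a maximal family of disjoint inconsistent sets of size at most two. The remaining coordinates form a consistent set. So if $x$ is $\varepsilon$-far from $\Pi$, the family has more than $\varepsilon n/2$ members.

Define a poset on $[n]\times\Sigma\times\{0,1\}$ by putting $(i,a,0)\prec(j,b,1)$ if no $y\in\Pi$ has $y_i=a$ and $y_j=b$. Here $i=j$ is allowed. Set
$$f(i,a,0)=\mathbf 1[x_i=a],\qquad f(i,a,1)=\mathbf 1[x_i\ne a].$$
If $x\in\Pi$, then $f$ is monotone. Disjoint inconsistent sets give disjoint violated pairs, so if $x$ is $\varepsilon$-far, then $f$ is $\varepsilon/(4|\Sigma|)$-far. Each query to $f$ costs one query to $x$. Apply Theorem 1. ∎

## 3. The lower bound for $r$ rounds

*Proof of Theorem 2.* Let $K=\lfloor(n/8)^{1/3}\rfloor$. Following [14], take two copies of $[2K]\times[2K^2]$ and put
$$(x,z)_0\prec(x+b,z+b^2)_1\qquad(b\in[K])$$
whenever both points exist. The pairs with a given $b$ form a matching $M_b$ of size at least $K^3$, and these matchings are edge-disjoint. Add isolated elements to reach size $n$. They come first, in a fixed order, in all the orders below.

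For $a\in[K]$, assign labels
$$(x,z)_0\mapsto(z-2ax,\ x),\qquad (y,w)_1\mapsto(w-2ay+a^2,\ y-a),$$
and order the elements lexicographically by label. Two elements have equal labels exactly when they form a pair of $M_a$. Along a pair of $M_b$, the first coordinate of the label increases by $(b-a)^2$.

Let $f_a^+$ be the order that breaks ties by putting side $0$ first, and let $f_a^-$ put side $1$ first. Then $f_a^+$ is monotone. The order $f_a^-$ violates all of $M_a$, so it is $\frac1{10}$-far for large $n$. The two orders agree on every set that contains no pair of $M_a$.

**Reduction to comparisons.** We recall Fischer's argument [10] to check that it preserves rounds. Describe an $r$-round, $q$-query tester by the probabilities of its next action after each history. An action is a batch of queries or a verdict.

Colour each $Y\subset\mathbb N$ with $|Y|\le n$ by the table of these probabilities, rounded to multiples of a small $\zeta>0$, over all histories whose set of observed values is $Y$. In this table, values are recorded by their ranks in $Y$. There are finitely many colours. By Ramsey's theorem, there is an infinite $H\subseteq\mathbb N$ on whose subsets the colour depends only on $|Y|$.

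Take $\zeta$ small and use inputs with values in $H$. We obtain an $r$-round, $q$-query algorithm that sees only relative orders and distinguishes $f_a^+$ from $f_a^-$ with advantage at least $1/4$, for every $a$. Fixing its coins gives a deterministic algorithm that distinguishes them for at least $K/4$ values of $a$. For each such $a$, its run on $f_a^+$ queries a pair of $M_a$.

**Counting runs.** Fix a set of at most $q$ elements. The order of any two of them under $f_a^+$ is determined by the signs of two polynomials in $a$, of degrees at most two and one. The nonzero polynomials among these have at most $3\binom q2$ roots in total. So as $a$ varies, at most $6\binom q2+1\le3q^2$ orders occur on the set.

Consequently, the runs on $f_1^+,\dots,f_K^+$ produce at most $(3q^2)^{r-1}$ different complete query sets. Each contains pairs from at most $q^2/4$ of the matchings. Thus $K\le(3q^2)^{r-1}q^2$, which gives
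$$q\ge K^{1/(2r)}/\sqrt3=\Omega(n^{1/(6r)}).\qquad∎$$

## 4. The lower bound for unlimited adaptivity

We encode the following search problem in a poset. There are many blocks, each with two hidden terms. A query tests many terms, but at most one in each block. Finding some hidden terms is easy, while finding both hidden terms of one block is hard.

### 4.1 The poset

Let $D$ be a large integer and $m=D^3$. Asymptotic notation in this section refers to $D\to\infty$. The set of *terms* is
$$\mathcal T=[m]\times\{0,1\}\times[D].$$
The term $(i,\sigma,a)$ belongs to *block* $i$ and *slot* $(i,\sigma)$. A *key* $\mathcal K$ consists of one term $t_{i,\sigma}$ from each slot. A set of terms is *thin* if it has at most $D$ terms and at most one from each block.

Suppose we have a finite set $X$ and thin sets $S(x)\subseteq S^+(x)\subseteq\mathcal T$ for each $x\in X$. Define a poset on $X\times\{0,1\}$ by putting $(x,0)\prec(y,1)$ if there are terms $t=(i,0,a)$ and $t'=(i,1,b)$ in a common block with
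$$S(x)\subseteq S^+(y)\cup\{t\},\qquad S(y)\subseteq S^+(x)\cup\{t'\}. \tag{4}$$
The poset does not depend on a key. Given a key $\mathcal K$, say that $(x,\sigma)$ has *colour* $i$ if
$$S(x)\cap\mathcal K=S^+(x)\cap\mathcal K=\{t_{i,\sigma}\}.$$
If this holds for no $i$, the element is uncoloured.

*Comparable coloured elements have the same colour.* Indeed, suppose $(x,0)\prec(y,1)$ have colours $i_0$ and $i_1$. Then $t_{i_0,0}\in S(x)\setminus S^+(y)$, so it is the term $t$ in (4). Likewise $t_{i_1,1}=t'$. Hence $i_0=i_1$.

**Lemma 9.** For large $D$, one can choose $X,S,S^+$ with $\ln|X|=O(\ln^3D\,\ln\ln D)$ so that the following holds for every key and every $J\subseteq[m]$. Any set that meets all comparable pairs of elements with a common colour in $J$ has size at least
$$\frac{|J|\,|X|}{2\cdot10^4\,m}.$$

### 4.2 Proof of Theorem 3, assuming Lemma 9

Choose the key uniformly. Independently choose uniform bits $\beta_{i,0}$ for $i\in[m]$. In the YES distribution set $\beta_{i,1}=\beta_{i,0}$. In the NO distribution set $\beta_{i,1}=1-\beta_{i,0}$. Define
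$$f(x,\sigma)=\begin{cases}\beta_{i,\sigma}&\text{if }(x,\sigma)\text{ has colour }i,\\ \sigma&\text{if }(x,\sigma)\text{ is uncoloured.}\end{cases}$$

Uncoloured elements lie in no violated pair, and comparable coloured elements share a colour. So every YES function is monotone.

In the NO distribution, with probability $1-o(1)$ at least $m/3$ blocks have $(\beta_{i,0},\beta_{i,1})=(1,0)$. All comparable pairs of these colours are violated. By Lemma 9, at least $|X|/(6\cdot10^4)$ values must then be changed.

**Indistinguishability.** Consider a deterministic adaptive algorithm with $q\le\sqrt D/10$ queries. We give it a stronger oracle. A query to $(x,\sigma)$ *tests* all terms of $S^+(x)$, and returns those in the key together with the bits of their slots. This determines $f(x,\sigma)$. A slot is *found* once its key term has been returned.

In either distribution, given the transcript, the key term of an unfound slot is uniform among that slot's untested terms. By thinness there are at least $D-q\ge D/2$ of these. So a test in an unfound slot succeeds with conditional probability at most $2/D$. A query makes at most $D$ tests, so the expected number of slots found at any time is at most $2q$.

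A *collision* occurs when both slots of a block are found. A query tests at most one term per block. It can therefore create a collision only by finding the partner of a previously found slot, and it has at most one attempt at each such partner. Hence
$$\Pr[\text{collision}]\le q\cdot2q\cdot\frac2D\le0.04.$$

A collision-free transcript reveals at most one bit from each block, so it has the same probability under both distributions. The transcript distributions are thus within total variation distance $0.04$. By averaging, the same bound holds for randomized algorithms. A tester would have advantage $1/3-o(1)$, so it needs more than $\sqrt D/10$ queries.

**Choice of parameters.** Given a large $n$, put
$$D=\left\lfloor\exp\big(c(\ln n/\ln\ln n)^{1/3}\big)\right\rfloor,$$
where the constant $c>0$ is small enough that $2|X|\le n$. Take $\lfloor n/(2|X|)\rfloor$ disjoint copies of the poset, with the same function on each. Add isolated elements of value $0$ to reach size $n$.

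The copies contain at least $n/2$ elements. So with probability $1-o(1)$, a NO function needs at least $n/(2.4\cdot10^5)>10^{-6}n$ changes. A query to the enlarged poset is simulated by at most one query to the original. ∎

### 4.3 Proof of Lemma 9

Let $\overline\Phi$ be the standard Gaussian tail function. Define
$$p=\frac1{10^4m},\qquad \overline\Phi(\tau)=p,\qquad \Delta=\frac1\tau,\qquad\kappa=\frac1{10\tau^2}.$$
The estimate $\overline\Phi(x)\sim e^{-x^2/2}/(x\sqrt{2\pi})$ gives $\tau^2=(2+o(1))\ln m$ and
$$\overline\Phi(\tau-6\Delta)=(e^6+o(1))p\le\frac1{20m}. \tag{5}$$

Let $d=\lceil6\kappa^{-2}\ln|\mathcal T|\rceil=\Theta(\ln^3D)$. By Hoeffding's inequality and a union bound, there are unit vectors $z_t\in\{\pm d^{-1/2}\}^d$, for $t\in\mathcal T$, with $|\langle z_s,z_t\rangle|\le\kappa$ whenever $s\ne t$.

Let $\mu$ be the standard Gaussian measure on $\mathbb R^d$. Split $\mathbb R$ into $d^5$ intervals of equal Gaussian measure, and let $X$ be the set of product cells in $\mathbb R^d$. Each cell has measure $1/|X|$, and $\ln|X|=5d\ln d$, as required.

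Write $[g]$ for the cell containing $g$, and fix a point $\hat x$ in each cell $x$. Set
$$S(x)=\{s:\langle z_s,\hat x\rangle\ge\tau-\Delta\},\qquad S^+(x)=\{s:\langle z_s,\hat x\rangle\ge\tau-4\Delta\}.$$
If this $S^+(x)$ is not thin, replace both sets by $\emptyset$.

Fix a key $\mathcal K$. For $g\in\mathbb R^d$, put
$$S^*(g)=\{s:\langle z_s,g\rangle\ge\tau-5\Delta\}.$$
Let $t,t'$ be the two key terms of a block, in either order. Call $g$ *nice for $(t,t')$* if:

- **(a)** $\tau\le\langle z_t,g\rangle\le2\tau$ and $|\langle z_{t'},g\rangle|\le2\tau$.
- **(b)** The cell $[g]$ has diameter at most $\Delta$.
- **(c)** $S^*(g)$ is thin and $S^*(g)\cap\mathcal K=\{t\}$.

**Claim.** Conditional on $\langle z_t,g\rangle\ge\tau$, a standard Gaussian $g$ is nice for $(t,t')$ with probability at least $3/4$.

*Proof.* The conditional probability that $\langle z_t,g\rangle>2\tau$ is $o(1)$. Now condition on any fixed value of $\langle z_t,g\rangle$ in $[\tau,2\tau]$. For $s\ne t$, the variable $\langle z_s,g\rangle$ is Gaussian, with variance at most $1$ and mean of absolute value at most $2\tau\kappa\le\Delta$. So (a) fails with probability $o(1)$.

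Each coordinate of $g$ is Gaussian, with variance at most $1$ and mean of absolute value at most $2\tau/\sqrt d\le1$. With probability at least $1-2/d$, all coordinates lie in $[-h,h]$, where $h=1+2\sqrt{\ln d}$. The standard Gaussian density on $[-h-1,h+1]$ is at least $d^{-3}$ for large $d$. So every interval of measure $d^{-5}$ that meets $[-h,h]$ has length at most $1/d$. The cell $[g]$ then has diameter at most $d^{-1/2}\le\Delta$. Thus (b) fails with probability $o(1)$.

By (5), each $s\ne t$ lies in $S^*(g)$ with probability at most $1/(20m)$. Condition (c) can fail in four ways.

1. Another key term lies in $S^*(g)$. This has probability at most $2m/(20m)=1/10$.
2. $|S^*(g)|>D$. Since $\mathbb E|S^*(g)\setminus\{t\}|\le D/10$, this has probability at most $1/10$.
3. Another term from the block of $t$ lies in $S^*(g)$. This has probability at most $2D/(20m)=o(1)$.
4. Two terms $s,s'$ from some other block both lie in $S^*(g)$. The Gaussian $\langle z_s+z_{s'},g\rangle$ has mean at most $2\Delta$ and variance at most $2+2\kappa$. So for a given pair the probability is at most
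$$\exp\left(-\frac{(2\tau-12\Delta)^2}{4+4\kappa}\right)=m^{-2+o(1)}.$$
There are at most $2D^2m=2m^{5/3}$ such pairs, so the total is $o(1)$.

The overall failure probability is at most $1/5+o(1)\le1/4$. ∎

For block $i$, let $t=t_{i,0}$ and $t'=t_{i,1}$. Let $\rho_i$ be the reflection that exchanges $z_t$ and $z_{t'}$:
$$\rho_ig=g-\frac{\langle z_t-z_{t'},g\rangle}{1-\langle z_t,z_{t'}\rangle}\,(z_t-z_{t'}).$$
It preserves $\mu$ and maps $\{g:\langle z_t,g\rangle\ge\tau\}$ onto $\{g:\langle z_{t'},g\rangle\ge\tau\}$. Define
$$\Omega_i=\{g:\ g\text{ is nice for }(t,t')\text{ and }\rho_ig\text{ is nice for }(t',t)\}.$$
By the claim, $\mu(\Omega_i)\ge p/2$. By (c), the sets $\Omega_i$ are pairwise disjoint, and so are the sets $\rho_i\Omega_i$.

Let $g\in\Omega_i$, $x=[g]$ and $y=[\rho_ig]$. We show that $(x,0)$ and $(y,1)$ are comparable and both have colour $i$.

By (b), the set originally defined as $S^+(x)$ is contained in $S^*(g)$. It is therefore thin and was not replaced. By (a) and (b), $t\in S(x)$. With (c), this shows that $(x,0)$ has colour $i$. In the same way, $(y,1)$ has colour $i$. In particular $t'\notin S(x)$ and $t\notin S(y)$.

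For $s\notin\{t,t'\}$, condition (a) gives
$$|\langle z_s,\rho_ig-g\rangle|\le\frac{4\tau\cdot2\kappa}{1-\kappa}\le\Delta.$$
With (b), this gives $|\langle z_s,\hat x-\hat y\rangle|\le3\Delta$. So $s\in S(x)$ implies $s\in S^+(y)$, and $s\in S(y)$ implies $s\in S^+(x)$. Hence (4) holds and $(x,0)\prec(y,1)$.

Finally, suppose $Y\subseteq X\times\{0,1\}$ meets all comparable pairs with a common colour in $J$. Let $A_\sigma\subseteq\mathbb R^d$ be the union of the cells $x$ with $(x,\sigma)\in Y$. For $i\in J$ and $g\in\Omega_i$, either $g\in A_0$ or $\rho_ig\in A_1$. Therefore
$$\frac{|J|p}{2}\le\sum_{i\in J}\Big(\mu(\Omega_i\cap A_0)+\mu(\rho_i\Omega_i\cap A_1)\Big)\le\mu(A_0)+\mu(A_1)=\frac{|Y|}{|X|}.$$
This proves Lemma 9. ∎

## 5. What remains open

For small fixed $\varepsilon$, let $Q(n)$ be the worst-case adaptive query complexity, for either Boolean or real-valued functions. We have shown that
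$$2^{(\log n)^{1/3-o(1)}}\le Q(n)\le2^{O(\log n/\log\log n)}.$$
This determines the polynomial exponent of $Q(n)$, but not the order of $\log Q(n)$. By Theorem 2, a tester for real-valued functions with $n^{o(1/\log\log n)}$ queries would need $\omega(\log\log n)$ rounds.

Our tester is obtained by solving a very large finite game that depends on the poset, and we do not claim that it is computationally efficient. It is open whether $n^{o(1)}$ queries can be achieved in time polynomial in $n$.

## References

1. S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. *J. ACM*, 2015.
2. K. Baker, A. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. *Math. Z.*, 1975.
3. B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. *FOCS*, 2011.
4. A. Belovs. Adaptive lower bound for testing monotonicity on the line. *APPROX/RANDOM*, 2018.
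5. A. Belovs, E. Blais. A polynomial lower bound for testing monotonicity. *STOC*, 2016.
6. A. Bhattacharyya, E. Grigorescu, K. Jung, S. Raskhodnikova, D. Woodruff. Transitive-closure spanners. *SIAM J. Comput.*, 2012.
7. X. Chen, A. De, S. Nadimpalli, R. Servedio, E. Waingarten. Lower bounds for convexity testing. *SODA*, 2025.
8. D. Chakrabarty, C. Seshadhri. An optimal lower bound for monotonicity testing over hypergrids. *Theory of Computing*, 2014.
9. F. Ergün, S. Kannan, R. Kumar, R. Rubinfeld, M. Viswanathan. Spot-checkers. *J. Comput. Syst. Sci.*, 2000.
10. E. Fischer. On the strength of comparisons in property testing. *Inf. Comput.*, 2004.
11. E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. *STOC*, 2002.
12. A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.*, 2008.
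13. P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA*, 2012.
14. Y. Yoshida. Testing monotonicity of real-valued functions on DAGs. arXiv:2602.15341, 2026.
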